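\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{conjecture}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\one}{\mathbf 1}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\sD}{\mathsf D}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}
\newcommand{\DM}{{\rm DM}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{R{\rm Hom}}
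\newcommand{\Fix}{{\rm Fix}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\rTr}{\widetilde{\rm Tr}}
\newcommand{\Ex}{{\rm Ex}}
\newcommand{\Spec}{{\rm Spec}\,}

\begin{document}

\title[Refined trace and Saito's conjecture]{Refined trace and Saito's conjecture for cohomological correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Saito's conjecture on characteristic classes from the identity of a constructible \'etale sheaf to cohomological correspondences with a quasi-finite projection, on any separated scheme of finite type over a perfect field of positive characteristic.

We lift the Lefschetz--Verdier trace of such a correspondence canonically to the Chow group of zero-cycles of the fixed point scheme. For the identity, we prove that the lifting equals, in the Chow group, the class defined by the characteristic cycle. We also show that the motivic trace of an endomorphism with finite coefficients depends only on its \'etale realization.
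\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $k$ be a perfect field of characteristic $p>0$ and $\Lambda$ a finite local ring of residue characteristic $\ell\neq p$. Let $X$ be a separated $k$-scheme of finite type with dualizing complex $\K_{X/k}$. Two characteristic classes are attached to an object $\F\in D_{\rm ctf}(X,\Lambda)$. The class $C_{X/k}(\F)\in H^0(X,\K_{X/k})$ of Abbes and Saito \cite{AS07} is the trace of the identity of $\F$. If $X$ admits a closed immersion $i$ into a smooth scheme, Saito \cite{Sai17} intersects the characteristic cycle $CC(i_*\F)$ with the zero section and obtains a class $cc_X(\F)\in\CH_0(X)$.

\begin{conjecture}[Saito, {\cite[Conjecture 6.8.1]{Sai17}}]\label{conj}
If $X$ is a closed subscheme of a smooth scheme, then $C_{X/k}(\F)$ is the cycle class of $cc_X(\F)$.
\end{conjecture}

Yang and Zhao \cite{YZ} prove this for $X$ smooth and quasi-projective. Recently, Saito, Xiong and Yang \cite[Theorem 4.8.2]{SXY} have settled the general case by microlocalization.

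\subsection{}
The identity is only one of the morphisms that have a trace. Let $c=(c_1,c_2):C\to X\times X$ be a correspondence and $\Fix(c)$ the inverse image of the diagonal. Every cohomological correspondence $u:c_2^*\F\to c_1^!\F$ has a trace
\[
\Tr(u)\in H^0(\Fix(c),\K_{\Fix(c)/k}),
\]
which gives the local terms of the Lefschetz--Verdier formula \cite[Expos\'e III]{SGA5}. Our main result extends Conjecture \ref{conj} to these classes.

\begin{theorem}[Definition \ref{def:rt} and Theorem \ref{thm:saito}]\label{thm:main}
Let $X$ be a separated $k$-scheme of finite type and $c:C\to X\times X$ a correspondence such that $c_1$ is quasi-finite. For every $\F\in D_{\rm ctf}(X,\Lambda)$ there is a canonical $\Lambda$-linear map
\begin{equation}
\rTr:\Hom(c_2^*\F,c_1^!\F)\longrightarrow \CH_0(\Fix(c))\otimes\Lambda
\end{equation}
with the following properties.
\begin{itemize}
\item[(1)] For every $u$, we have $\Tr(u)={\rm cl}(\rTr(u))$ in $H^0(\Fix(c),\K_{\Fix(c)/k})$.
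\item[(2)] If $X$ is a closed subscheme of a smooth scheme, then
\begin{equation}
\rTr({\rm id}_\F)=cc_X(\F)\otimes1\quad{\rm in}\quad\CH_0(X)\otimes\Lambda.
\end{equation}
\end{itemize}
\end{theorem}

We call $\rTr$ the \emph{refined trace}. Conjecture \ref{conj} is the image of (2) under the cycle class map. The theorem applies to every self-map $f:X\to X$ and every $u:f^*\F\to\F$, in particular to wild automorphisms. There is no condition on the singularities of $X$, on the ramification of $\F$, or on the dimension of the fixed locus. On the other hand, the hypothesis on $c_1$ cannot be removed: if its fibers are curves, $\Tr(u)$ need not be algebraic (Remark \ref{rem:sharp}).

The refined trace has the expected functorial properties.

\begin{proposition}[Proposition \ref{prop:func} and Corollary \ref{cor:push}]
The refined trace commutes with open restriction and with finite push-forward. For endomorphisms, it is additive and commutes with every proper push-forward.
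\end{proposition}

For correspondences other than the diagonal, we do not prove the compatibility with proper morphisms that are not finite. The finite case already gives the following formula. It covers an automorphism $g$ of finite order of a quasi-projective scheme, with $Y=X/\langle g\rangle$.

\begin{corollary}[Corollary \ref{cor:eigen}]
Let $\Lambda$ be a sufficiently large finite field. Assume that $c_1$ is finite, and let $q:X\to Y$ be a finite morphism to a closed subscheme of a smooth scheme, with $qc_1=qc_2$. Then the image of $\rTr(u)$ in $\CH_0(Y)\otimes\Lambda$ is
\[
\sum_{\lambda\in\Lambda}cc_Y((q_*\F)_\lambda)\otimes\lambda,
\]
where the $(q_*\F)_\lambda$ are the generalized eigenspaces of the endomorphism induced by $u$.
\end{corollary}

\subsection{}
Let us compare with earlier work. For a correspondence on a \emph{motive}, the trace is algebraic by construction; see Olsson \cite{Ols16}, Cisinski \cite{Cis} and Jin--Yang \cite{JY21}. In Theorem \ref{thm:main} no motivic origin of $(\F,u)$ is assumed. Abe \cite{Abe} constructs a class in $\CH_0(X)[1/p]$ which extends $cc_X(\F)$ to all $X$, and proves that it commutes with proper push-forward and nearby cycles. His class is an invariant of the class of $\F$ in the Grothendieck group, whereas ours is attached to a morphism $u$. The link between motivic traces and characteristic cycles is provided by the next result.

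\begin{theorem}[Corollary \ref{cor:mot}]\label{thm:intromot}
Let $w$ be an endomorphism of a constructible motive $M\in\DM_{\rm cdh}(X,\Lambda)$. The motivic trace of $w$ in $\CH_0(X)\otimes\Lambda$ equals the refined trace of the \'etale realization of $w$.
\end{theorem}

\subsection{}
The main idea is to lift the kernel $\F\boxtimes D_{X/k}(\F)$ on $X\times X$ to a motive, without lifting $\F$. On a product of two strata, the kernel is given by representations of a product of two Galois groups. We resolve them by permutation modules and obtain Artin motives (for this dictionary, see \cite{BG}). These motives are in general not external products. Nevertheless, extension by zero in the first variable commutes for them with direct image in the second (Proposition \ref{prop:product}). Combined with a semi-purity statement (Proposition \ref{prop:purity}), this lets us glue the pieces, and lift both $u$ and the evaluation map in a unique way.

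For Theorem \ref{thm:main}.(2) we use Laumon's deformation by Artin--Schreier sheaves \cite{Lau87}. The idea of iterating this deformation until the support becomes finite is due to Abe \cite{Abe}; we apply it to motivic kernels. The last step is an induction by pencils, as in \cite{UYZ} and \cite{YZ}. We do not use the known cases of Conjecture \ref{conj}. Abe's push-forward theorem is needed only to obtain (2) for schemes that are not quasi-projective.

\subsection{}
Section \ref{sec:product} studies the motives on $X\times X$ that occur in the construction. Section \ref{sec:trace} defines the refined trace and proves Theorem \ref{thm:main}.(1). In Section \ref{sec:diag} we treat the diagonal correspondence and prove Theorem \ref{thm:intromot}. The comparison with characteristic cycles is carried out in Section \ref{sec:appl}.

\subsection*{Notation and Conventions}
\begin{enumerate}
\item Schemes are separated and of finite type over the base field, unless they are obtained by localization. Strata are smooth and connected. We write $\delta:X\to X\times X$ for the diagonal, and omit $R$ and $L$ in the six operations.
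\item We put $\langle n\rangle=(n)[2n]$. The residue field of $\Lambda$ is denoted by $\Lambda_0$.
\item Until \ref{sub:limit}, we assume that $k$ has finite $\ell$-cohomological dimension.
\end{enumerate}

\section{Motives of product type}\label{sec:product}

\subsection{}\label{sub:DM}
Let $\DM(Y)=\DM_{\rm cdh}(Y,\Lambda)$ be the category of motives of \cite{CD15}, with its stable $\infty$-categorical enhancement. Let $\one$ be its unit, $\omega_Y$ the dualizing motive and $D$ the duality functor. We put $R\Gamma(Y,M)=\RHom(\one,M)$. We use the following facts.
\begin{itemize}
\item[(M1)] The categories $\DM(Y)$ have the six operations and are compactly generated. The compact objects, called constructible, are stable under the operations and satisfy biduality. The functors $f^*,f_*,f_!,f^!$ commute with direct sums \cite{CD15}. Universal homeomorphisms induce equivalences \cite{EK20}; in particular, a base field may be replaced by its perfection.
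\item[(M2)] These four functors commute with external products over $k$. For $M$ constructible, $DM\boxtimes N\simeq R\mathcal Hom({\rm pr}_1^*M,{\rm pr}_2^!N)$ \cite[\S2]{JY21}. Constructible motives over $k$ are dualizable.
\item[(M3)] We have $H^0(Y,\omega_Y)=\CH_0(Y)\otimes\Lambda$ and $R\Gamma(Y,\one)=R\Gamma_{\rm cdh}(Y,\Lambda)$ \cite{CD15,Kel17}.
\item[(M4)] The \'etale realization $\rho:\DM(Y)\to D(Y,\Lambda)$ commutes with direct sums, and with the six operations on constructible objects \cite{CD15,CD16}. On $H^0(Y,\omega_Y)$ it is the cycle class map.
\end{itemize}
By our assumption on $k$, the functor $\rho$ commutes with $f_*$ and $f^!$ on all objects, and its right adjoint $\rho_*$ commutes with direct sums. Put $\E=\rho_*\Lambda\in\DM(k)$, and let $\E^\sharp$ be the cone of $\one\to\E$. For every $M\in\DM(Y)$ we have
\begin{equation}\label{eq:smash}
M\otimes\E\xrightarrow{\simeq}\rho_*\rho M.
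\end{equation}
Indeed, it suffices to map a constructible $N$ to both sides, with $M$ constructible. Let $R\in\DM(k)$ be the direct image of $R\mathcal Hom(N,M)$. It is dualizable, so $\RHom(N,M\otimes\E)=R\Gamma(k,R\otimes\E)=R\Gamma(k,\rho R)=\RHom(\rho N,\rho M)$.

Put $K=k(t)$. For a closed point $v\in\mathbb P^1_k$ with local ring $\mathcal O_v$, we define
\[
\chi_v=i^*j_*:\DM(Y_K)\to\DM(Y_{k(v)}),\qquad Y_K\xrightarrow{\ j\ }Y_{\mathcal O_v}\xleftarrow{\ i\ }Y_{k(v)}.
\]

\subsection{}\label{sub:split}
A \emph{split torsor} on $U_1\times U_2$ is a torsor $\T=V_1\times V_2$ under $G=G_1\times G_2$, where $V_r\to U_r$ is a torsor under a finite group $G_r$. A finite $\Lambda[G]$-module $N$ defines a local system $N^\T$. A finite $G$-set $S$ defines a finite \'etale cover $\pi:S^\T\to U_1\times U_2$, and we put $[S]^\T=\pi_*\one$.

A finite \'etale cover, or a local system of finite $\Lambda$-modules, is called \emph{split} if it becomes constant on each connected component of some split torsor $\T$. A split cover $W$ is open and closed in $S^\T$, where $S$ is the set of components of its pull-back to $\T$. A split local system $L$ is a direct summand of $\Gamma(\T,L)^\T$.

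The prime-to-$p$ geometric fundamental group commutes with products \cite{Org03}. Hence \emph{a cover or a local system is split if its geometric monodromy groups have order prime to $p$}. It follows that split local systems are stable under extensions, since an extension of constant local systems has an $\ell$-group as monodromy group. They are also stable under subquotients.

\begin{definition}
Let $\sP_c(X_1,X_2)\subseteq\DM(X_1\times X_2)$ be the thick subcategory generated by the objects
\begin{equation}\label{eq:gen}
(f_1\times f_2)_![S]^\T(n),
\end{equation}
where $f_r:U_r\to X_r$ are any morphisms, $\T$ is a split torsor on $U_1\times U_2$ and $n\in\mathbb Z$. Let $\sP(X_1,X_2)$ be the localizing subcategory that they generate. Its objects are said to be \emph{of product type}. We use the same definition over $K$.
\end{definition}

External products of constructible motives lie in $\sP_c$. By base change and the projection formula, $\sP_c$ is stable under $(f_1\times f_2)^*$ and $(f_1\times f_2)_!$, and under tensor product with $[S]^\T$ or with a constructible motive over $k$. Further stability properties come from toric geometry.

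\subsection{}
By a \emph{toroidal pair} $(\overline W,W)$ we mean a log regular fs Zariski log scheme $\overline W$, essentially of finite type over $k$, together with the locus $W$ where the log structure is trivial. Let $Z\subseteq\overline W\setminus W$ be the support of a Cartier divisor, possibly empty. We put
\[
N_Z=j_*J_!\one,\qquad W\xrightarrow{\ J\ }\overline W\setminus Z\xrightarrow{\ j\ }\overline W.
\]
The normalization of a toroidal pair in a finite \'etale cover of $W$ with $\ell$-group monodromy is Kummer \'etale, by Abhyankar's lemma. It is therefore again a toroidal pair.

\begin{lemma}\label{lem:toric}
\begin{itemize}
\item[(1)] The restriction of $N_Z$ to a log stratum $S$ of $\overline W$ lies in the thick subcategory generated by the $\one_S(n)$.
\item[(2)] Let $Y$ be smooth and $B\subseteq Y$ a strict normal crossings divisor. Let $\overline W$ be the normalization of $Y$ in a cover $W\to Y\setminus B$ with $\ell$-group monodromy, and $Z$ the inverse image of a union of components of $B$. Then $N_Z$ vanishes above each of the remaining components of $B$.
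\end{itemize}
\end{lemma}

\begin{proof}
(1) Choose a log blow-up $r:\widetilde W\to\overline W$ with $\widetilde W$ regular and with strict normal crossings boundary \cite[\S10]{Kat94}. Then $N_Z=r_*N_{r^{-1}(Z)}$. By purity, $N_{r^{-1}(Z)}$ is an iterated extension of shifts and twists of the extensions by zero of the units of the strata. A stratum of $\widetilde W$ above $S$ is a torsor under a split torus over $S$. The $!$-direct image of the unit of such a torsor is an iterated extension of shifts of the $\one_S(n)$. Now apply proper base change.

(2) We first recall the contraction argument of \cite{Spr84}. Let $h:\mathbb A^1\times T\to T$ be an action of the multiplicative monoid $\mathbb A^1$, and $\varpi:T\to\Spec k$ the structure map. Suppose that $M\in\DM(T)$ vanishes on $h(0\times T)$ and that $h^*M\simeq{\rm pr}^*M$ on $\mathbb G_m\times T$. Then
\begin{equation}\label{eq:contract}
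\varpi_*M=0.
\end{equation}
Indeed, $h^*M$ is extended by zero from $\mathbb G_m\times T$, so the isomorphism extends to a map $h^*M\to{\rm pr}^*M$. This gives $\varpi_*M\to(\varpi\,{\rm pr})_*{\rm pr}^*M$. Its restriction to $1\in\mathbb A^1$ is an isomorphism, and its restriction to $0$ is zero. The two restrictions agree by homotopy invariance.

Let $z_1,\dots,z_m$ be local equations of the components of $B$ through the image of a point $w\in\overline W$. Assume that $z_1=0$ is one of the remaining components. Since $k$ is perfect, a chart at $w$ gives a smooth morphism from a neighborhood of $w$ to $T=\Spec k[P]$, sending $w$ to the vertex $o$. Here $\mathbb N^m\subseteq P=P^{\rm gp}\cap\mathbb Q_{\geq0}^m$, and the basis of $\mathbb N^m$ corresponds to the $z_i$ up to units. By smooth base change, it suffices to show $N_Z|_o=0$ on $T$.

A multiple of the sum of the coordinates of $\mathbb Q^m$ defines an action of $\mathbb A^1$ contracting $T$ to $o$. Applying \eqref{eq:contract} to the extension by zero of $N_Z|_{T\setminus o}$, we get $N_Z|_o=\varpi_*N_Z$. This is the direct image of $J_!\one$ from $T\setminus Z$. A multiple of the first coordinate defines a second action. It fixes $z_2,\dots,z_m$, so it preserves $T\setminus Z$, and $0$ sends $T$ into $\{z_1=0\}$. Hence $\varpi_*N_Z=0$ by \eqref{eq:contract}.
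\end{proof}

\begin{proposition}\label{prop:product}
Let $i_r:U_r\to X_r$ $(r=1,2)$ be immersions.
\begin{itemize}
\item[(1)] The functors $(1\times i_2)_*$ and $(1\times i_2)^!$ preserve $\sP_c$.
\item[(2)] For $M\in\sP(U_1,U_2)$, the canonical map
\begin{equation}\label{eq:exchange}
(i_1\times1)_!(1\times i_2)_*M\longrightarrow(1\times i_2)_*(i_1\times1)_!M
\end{equation}
is an isomorphism.
\item[(3)] Every object of $\sP_c(X_1,X_2)$ is dualizable on a product of dense open subsets.
\item[(4)] The functor $\chi_v$ sends $\sP_c(X_{1,K},X_{2,K})$ into $\sP_c(X_{1,k(v)},X_{2,k(v)})$.
\end{itemize}
\end{proposition}

\begin{proof}
We use Gabber's theorem \cite[Expos\'e X, Theorems 2.1 and 2.4]{ILO14} in the following form. Let $\mathcal O$ be a perfect field of characteristic $p$, or one of the rings $\mathcal O_v$. Let $Y$ be integral, flat and of finite type over $\mathcal O$, and $U$ a dense open subset of its generic fiber. Then there are a projective alteration $Y'\to Y$ of degree prime to $\ell$, with $Y'$ regular, and a strict normal crossings divisor containing the inverse image of $Y\setminus U$, such that $Y'$ is log smooth over a regular finite extension $\mathcal O'$ of $\mathcal O$. Here $\mathcal O'$ has the trivial log structure in the first case, and that of its closed points in the second.

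Each assertion is checked on the generators \eqref{eq:gen}, by induction on $\dim U_1+\dim U_2$. Within this proof, $U_r$ denotes the source of $f_r$. Removing a nowhere dense closed subset from $U_r$ changes \eqref{eq:gen} by a generator of smaller dimension. If $U'_r\to U_r$ is, up to a universal homeomorphism, finite \'etale of degree prime to $\ell$, then \eqref{eq:gen} is a direct summand of the generator for $U'_r$. So we may assume $U_r$ integral, and replace it by any scheme that is generically finite over it of degree prime to $\ell$.

Passing to the quotient of $V_r$ by a Sylow subgroup, we may assume that $G_r$ is an $\ell$-group. We then compactify $f_r$ and apply Gabber's theorem. Thus $U_r=\overline U_r\setminus B_r$, where $\overline U_r$ is smooth and proper over $X_r$ and $B_r$ has strict normal crossings. (Smoothness is meant over $k$.) Let $\overline W$ be the normalization of $\overline U_1\times\overline U_2$ in $W=S^\T$, and $g:\overline W\to X_1\times X_2$ the resulting proper morphism. Up to a twist, the generator is $g_*N_\emptyset$.

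(1) and (2). The assertions for closed immersions are either trivial or follow from the open case by localization. So let $i_r$ be open, with complement $Z_r$. Every object of product type on the open part is a restriction of one on $X_1\times X_2$, so we may work with generators on $X_1\times X_2$. By blowing up before applying Gabber's theorem, we arrange that the inverse image of $Z_r$ in $\overline U_r$ is either $\overline U_r$ or a union of components of $B_r$.

The functor $(1\times i_2)_*(1\times i_2)^*$ sends the generator either to $0$ or to $g_*N_Z$, where $Z=g^{-1}(X_1\times Z_2)$. Each stratum of $\overline W$ is finite \'etale over a product of strata, with $\ell$-group monodromy, so it is split. Hence (1) follows from Lemma \ref{lem:toric}.(1).

For (2), we must show that the target of \eqref{eq:exchange} vanishes on $Z_1\times X_2$. For the restriction of a generator, this target is zero if some $\overline U_r$ maps into $Z_r$. Otherwise it is $g_*N_Z$, and we apply Lemma \ref{lem:toric}.(2).

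(3) We may assume $X_r$ integral and $f_r$ dominant. This time we apply Gabber's theorem over the perfection of the function field of $X_r$, and spread out. After shrinking $X_r$ and passing to a radicial cover, $(\overline U_r,B_r)$ is a smooth proper pair over $X_r$. Then $\overline W$ is proper and log smooth over $X_1\times X_2$. A log blow-up of it is smooth and proper, with a relative strict normal crossings boundary. So $g_*N_\emptyset$ is an iterated extension of shifts of motives of smooth proper schemes, and these are dualizable.

(4) We compactify $U_r$ over $X_{r,\mathcal O_v}$ and apply Gabber's theorem over $\mathcal O_v$. Thus $\overline U_r$ is log smooth over a finite extension $\mathcal O_r$, with fraction field $K_r$. Let $\mathcal O'$ be the normalization of $\mathcal O_v$ in $(K_1\otimes_KK_2)_{\rm red}$, and form the fiber product of fs log schemes
\[
Y=\overline U_1\times_{\mathcal O_1}\Spec\mathcal O'\times_{\mathcal O_2}\overline U_2.
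\]
It is log smooth over $\mathcal O'$ and finite over $\overline U_1\times_{\mathcal O_v}\overline U_2$. Its open stratum is $(U_1\times_KU_2)_{\rm red}$. Let $\overline W$ be its normalization in $W$, and $Z$ the special fiber. Then $\chi_v$ of the generator is the direct image of $N_Z|_Z$.

Let $S_r$ be a stratum of the special fiber of $\overline U_r$. After an extension of $k(v)$, and up to nilpotents, $Y$ is above $S_1\times_{k(v)}S_2$ a disjoint union of torsors under finite diagonalizable groups. These groups are dual to the torsion subgroups of the amalgamated sums of the characteristic groups. Up to a universal homeomorphism, such a torsor is an abelian cover of degree prime to $p$. The strata of $\overline W$ are covers of those of $Y$ with $\ell$-group monodromy. By \ref{sub:split}, every stratum in $Z$ is therefore a split cover of some $S_1\times_{k(v)}S_2$, up to a universal homeomorphism. We conclude by Lemma \ref{lem:toric}.(1).
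\end{proof}

\section{Refined trace}\label{sec:trace}

\subsection{}\label{sub:resol}
Let $G$ be a finite group and $N$ a finite $\Lambda[G]$-module. We call a left resolution $P_\bullet\to N$ by permutation modules $\Lambda[S_n]$, with $S_n$ finite, \emph{good} if $P_\bullet^H\to N^H$ is a resolution for every subgroup $H\subseteq G$. Good resolutions exist: the map $\bigoplus_H\bigoplus_{x\in N^H}\Lambda[G/H]\to N$ is surjective on all fixed points, and we iterate. The tensor product of a good resolution with a permutation module is good.

Let $\T$ be a $G$-torsor on a scheme $U$. Morphisms of permutation modules define finite correspondences between the associated covers. So $P_\bullet$ gives a complex of sheaves with transfers, and hence a motive
\[
A=P_\bullet^\T\in\DM(U),\qquad\rho A=N^\T.
\]
We call $A$ an \emph{Artin lifting} of $N^\T$. It is the colimit of its brutal truncations. The motive $[S]^\T$ is an example. In this section, $Q$ denotes either of the two motives $\E$ and $\E^\sharp[1]$.

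\begin{lemma}\label{lem:positive}
Let $i:U\to Y$ be an immersion, $A$ an Artin lifting on $U$, and $g:C\to Y$ a quasi-finite morphism. Then $\RHom(g_!\one,i_!A\otimes Q)$ lies in $D^{\geq0}$. It lies in $D^{\geq1}$ if $g(C)\cap U=\emptyset$.
\end{lemma}

\begin{proof}
For $M\in\DM(Y)$, let $\mathbf R(M)$ be the cdh sheaf of complexes $T\mapsto R\Gamma(T,M|_T)$ on $Y$-schemes. The functor $\mathbf R$ commutes with colimits. The henselian valuation rings $V$ of finite rank over $Y$ form a conservative family of points (cf. \cite{GK15}). We first show that
\begin{equation}\label{eq:stalk}
\mathbf R(i_!A)_V=H^0_{\text{\'et}}(V,i_!N^\T),\quad\text{placed in degree }0.
\end{equation}

Extend $R\Gamma_{\rm cdh}(-,\Lambda)$ by continuity to all affine $k$-schemes. It is insensitive to nilpotents, and by passage to the limit it satisfies excision for integral morphisms. We claim that its value on a local scheme $Z$ finite over $V$ is $\Lambda$. We argue by induction on the number of points of $Z$, which we may take reduced. If $Z$ is reducible, it is the union of two smaller closed subsets, which are local and have local intersection. If $Z$ is integral, its normalization $\widetilde Z$ is the spectrum of a henselian valuation ring. The map $\widetilde Z\to Z$ is an isomorphism over the generic point, which is open. The reduced complement of that point in $\widetilde Z$ is empty or is again the spectrum of a henselian valuation ring. In both cases excision proves the claim.

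Now let $f:W\to Y$ be quasi-finite. By Zariski's main theorem, $f_!\one$ is the fiber of $\overline f_*\one\to\overline f{}'_*\one$, where $\overline f$ is finite and $\overline f{}'$ is its restriction to a closed subscheme. By (M3) and the claim, $\mathbf R(f_!\one)_V=H^0_{\text{\'et}}(V,f_!\Lambda)$. Therefore $\mathbf R(i_!A)_V$ is zero if the closed point of $V$ does not map to $U$. Otherwise it is $P_\bullet^H$, where $H$ is the decomposition group of $\T$ at that point. Since $P_\bullet$ is good, this proves \eqref{eq:stalk}.

By \eqref{eq:smash}, we have $\mathbf R(i_!A\otimes\E)_V=R\Gamma_{\text{\'et}}(V,i_!N^\T)$. Hence for $M=i_!A\otimes Q$ the stalk $\mathbf R(M)_V$ lies in $D^{\geq0}$, and it vanishes unless the closed point of $V$ maps to $U$.

After stratifying $C$ and disregarding a universal homeomorphism, we may assume that $C$ is closed in an \'etale $Y$-scheme $T$. Then $\RHom(g_!\one,M)$ is the fiber of $R\Gamma(T,M)\to R\Gamma(T\setminus C,M)$, so it lies in $D^{\geq0}$. Its $H^0$ consists of the sections of $\mathcal H^0\mathbf R(M)$ on $T$ that vanish on $T\setminus C$. If $g(C)\cap U=\emptyset$, all the germs of such a section are zero.
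\end{proof}

\subsection{}
Let $i_r:U_r\to X_r$ be immersions, with $U_r$ smooth of pure dimension $d_r$. For a motive or an \'etale complex $M$ on $U_1\times U_2$, we put
\begin{equation}
\Ex(M)=\Ex_{U_1,U_2}(M)=(1\times i_2)_*(i_1\times1)_!M\langle d_2\rangle.
\end{equation}
This functor is fully faithful. Artin liftings on $U_1\times U_2$ will always be formed with split torsors.

\begin{proposition}[Semi-purity]\label{prop:purity}
Let $A$ be an Artin lifting on $U_1\times U_2$, and $c:C\to X_1\times X_2$ a morphism with $c_1$ quasi-finite. Then $\RHom(c_!\one,\Ex(A\otimes Q))$ lies in $D^{\geq0}$. It lies in $D^{\geq1}$ if $c(C)$ does not meet $U_1\times U_2$.
\end{proposition}

\begin{proof}
By adjunction we may assume $X_2=U_2$. By noetherian induction we may replace $C$ by any non-empty open subset of $C_{\rm red}$. So let $C$ be integral with generic point $y$, and write $A=P_\bullet^{V_1\times V_2}$.

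The field $k(y)$ is finite over $k(c_1(y))$. Hence the torsor $c_2^*V_2$ at $y$ comes from a finite \'etale extension of the henselization of $X_1$ at $c_1(y)$. After shrinking $C$, we obtain an \'etale $X_1$-scheme $T$, an $X_1$-morphism $g:C\to T$ and a $G_2$-torsor $V$ on $T$ with $g^*V\simeq c_2^*V_2$. Let
\[
Y'={\rm Isom}({\rm pr}_1^*V,{\rm pr}_2^*V_2)\longrightarrow T\times U_2.
\]
The morphism $e:Y'\to X_1\times U_2$ is \'etale, and $s:Y'\to T$ is smooth of relative dimension $d_2$. Moreover $c$ lifts to $\tilde c:C\to Y'$ with $s\tilde c=g$.

Let $i:U\to T$ be the base change of $i_1$. Let $A'$ be the Artin lifting on $U$ defined by $P_\bullet$ and by the torsors $V_1$ and $V$. By the definition of $Y'$, we have $e^!\Ex(A\otimes Q)\simeq s^!(i_!A'\otimes Q)$. Applying $\tilde c^!$ gives $c^!\Ex(A\otimes Q)\simeq g^!(i_!A'\otimes Q)$. Both assertions now follow from Lemma \ref{lem:positive}.
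\end{proof}

\subsection{}
From now on, we fix $c:C\to X\times X$ with $c_1$ quasi-finite. We let $U_1,U_2$ run through the smooth connected locally closed subschemes of $X$, and define two classes of objects of $\DM(X\times X)$.
\begin{itemize}
\item $\sL$ is generated by the $\Ex([S]^\T)$ under $[1]$, extensions, direct sums and direct summands.
\item $\sR$ is generated by the $\Ex(A\otimes Q)$ under $[-1]$, extensions and direct summands.
\end{itemize}
The class $\sL$ contains every $\Ex(A)$. It is contained in $\sP(X,X)$ by Proposition \ref{prop:product}.(1).

\begin{corollary}\label{cor:orth}
Let $M\in\sL$ and $M'\in\sR$.
\begin{itemize}
\item[(1)] The complexes $\RHom(c_!\one,M')$, $\RHom(M,\delta_*\omega_X\otimes Q)$ and $\RHom(M,M')$ lie in $D^{\geq0}$.
\item[(2)] If $U_1\times U_2$ and $U'_1\times U'_2$ are disjoint, then $\RHom(\Ex_{U_1,U_2}(A),\Ex_{U'_1,U'_2}(A'\otimes Q))$ lies in $D^{\geq1}$.
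\item[(3)] The realization $\Hom(M,\delta_*\omega_X)\to\Hom(\rho M,\delta_*\K_{X/k})$ is bijective.
\end{itemize}
\end{corollary}

\begin{proof}
For (1) and (2), we may assume $M=\Ex_{U_1,U_2}([S]^\T)$ and $M'=\Ex_{U'_1,U'_2}(A'\otimes Q)$. The first complex is covered by Proposition \ref{prop:purity}. Dualizing \eqref{eq:exchange}, we find
\begin{equation}\label{eq:dual}
DM\simeq(i_1\times1)_*(1\times i_2)_![S]^\T\langle d_1\rangle.
\end{equation}
After exchanging the two factors, this is $\Ex_{U_2,U_1}([S]^\T)$. The second complex equals $\RHom(\delta_*\one,DM\otimes Q)$, so Proposition \ref{prop:purity} applies to it as well.

By (M2), the third complex is $\RHom(\Delta_*\one,DM\boxtimes M')$, where $\Delta:X^2\to X^4$ sends $(x,y)$ to $(x,y,x,y)$. Write $X^4=X_1\times X_2$, where $X_1$ consists of the coordinates $2,3$ and $X_2$ of the coordinates $1,4$. By \eqref{eq:dual} and (M2),
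\[
DM\boxtimes M'\simeq\Ex_{U_2\times U'_1,\,U_1\times U'_2}\big(([S]^\T\boxtimes A')\otimes Q\big).
\]
The motive $[S]^\T\boxtimes A'$ is an Artin lifting, and its torsor is split for this new decomposition. The projection of $\Delta$ to $X_1$ is an isomorphism. Hence Proposition \ref{prop:purity} gives the last assertion of (1), and also (2).

Finally, (3) follows from \eqref{eq:smash} and from (1) with $Q=\E^\sharp[1]$.
\end{proof}

In the same way, (1) gives ${\rm End}(A)={\rm End}(\rho A)$ for an Artin lifting $A$. Thus every split local system is the realization of a direct summand of an Artin lifting. We also call such summands Artin liftings. Corollary \ref{cor:orth} remains valid for them.

\subsection{}\label{sub:D}
Let $\sD(X)\subseteq D(X\times X,\Lambda)$ be the thick subcategory generated by the external products $\F_1\boxtimes_{\Lambda_0}\F_2$ with $\F_r\in D^b_c(X,\Lambda_0)$. Filtering $\Lambda$ by the powers of its maximal ideal, we see that $\F\boxtimes D_{X/k}(\F)\in\sD(X)$ for $\F\in D_{\rm ctf}(X,\Lambda)$.

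Since $\Lambda_0$ is perfect, a simple $\Lambda_0[G_1\times G_2]$-module is a direct summand of an external tensor product. By the K\"unneth formulas, $\sD(X)$ therefore contains $\Ex(L)$ for every split local system $L$. For the same reason it contains $\rho\,\sP_c(X,X)$.

Let $P\in\sD(X)$. For every sufficiently fine stratification $(i_\alpha:U_\alpha\to X)$, the cohomology sheaves of
\[
P_{\alpha\beta}=(i_\alpha\times1)^*(1\times i_\beta)^!P\langle-\dim U_\beta\rangle
\]
are split local systems. This is clear for the generators, and it passes to cones and summands by \ref{sub:split}. By localization in the second variable and then in the first, $P$ has a finite filtration with graded pieces $\Ex_{U_\alpha,U_\beta}(P_{\alpha\beta})$, one for each pair $(\alpha,\beta)$.

\begin{proposition}\label{prop:model}
For every $P\in\sD(X)$ there are distinguished triangles
\begin{equation}\label{eq:model}
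P^-\to P\to P^+\xrightarrow{+1},\qquad M_P\to\rho_*P^+\to M'_P\xrightarrow{+1}
\end{equation}
with the following properties:
\begin{itemize}
\item[(a)] $P^-$ is a finite iterated extension of objects $\rho M[1]$ with $M\in\sL$;
\item[(b)] $P^+\in\sD(X)$ and $\rho_*P^+\in\sR\cap\sP(X,X)$;
\item[(c)] $M_P\in\sL$ and $M'_P[1]\in\sR$.
\end{itemize}
The maps $P\to P^+$ and $M_P\to\rho_*P^+$ are unique up to unique isomorphism, and are functorial in $P$.
\end{proposition}

\begin{proof}
Let $P_1,P_2\in\sD(X)$ be equipped with such triangles. By Corollary \ref{cor:orth}.(1), the groups $\Hom(P_1^-,P_2^+[n])$ and $\Hom(M_{P_1},M'_{P_2}[n])$ vanish for $n\leq0$. This gives uniqueness and functoriality.

For the existence, suppose first that $P=\Ex(P_{\alpha\beta})$. Let $A$ be an Artin lifting of $\mathcal H^0(P_{\alpha\beta})$, and put
\[
P^-=\Ex(\tau_{<0}P_{\alpha\beta}),\qquad P^+=\Ex(\tau_{\geq0}P_{\alpha\beta}),\qquad M_P=\Ex(A).
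\]
By \eqref{eq:smash}, $M'_P$ is an extension of $\rho_*\Ex(\tau_{>0}P_{\alpha\beta})$ by $\Ex(A\otimes\E^\sharp)$, and (a)--(c) hold.

In general we use induction on the length of the filtration in \ref{sub:D}. We show that the terms of \eqref{eq:model} can be taken to be iterated extensions of the corresponding terms for the graded pieces. Write $P$ as the cone of a map $P_2[-1]\to P_1$, where $P_1$ and $P_2$ involve disjoint sets of pairs $(\alpha,\beta)$. By Corollary \ref{cor:orth}.(2),
\[
\Hom(P_2^-[-1],P_1^+)=0\qquad{\rm and}\qquad\Hom(M_{P_2}[-1],M'_{P_1})=0.
\]
By the first equality, $P_2[-1]\to P_1$ extends to a morphism between the first cofiber sequences in \eqref{eq:model}. By the second, the resulting map $\rho_*P_2^+[-1]\to\rho_*P_1^+$ extends to a morphism between the second ones. Taking cones gives the triangles for $P$.
\end{proof}

\subsection{}
A \emph{triple} on $c$ consists of an object $P\in\sD(X)$ and two morphisms
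\[
c_!\Lambda\xrightarrow{\ a\ }P\xrightarrow{\ b\ }\delta_*\K_{X/k}.
\]
A morphism $(P,a,b)\to(P',a',b')$ is a map $\varphi:P\to P'$ with $a'=\varphi a$ and $b=b'\varphi$. By base change, $ba$ is an element of $H^0(\Fix(c),\K_{\Fix(c)/k})$. A \emph{motivic triple} $c_!\one\to M\to\delta_*\omega_X$ is defined in the same way, with $M\in\sP(X,X)$. Its composition lies in $\CH_0(\Fix(c))\otimes\Lambda$.

Let $(P,a,b)$ be a triple. By Corollary \ref{cor:orth}.(1) we have $\Hom(c_!\one,M_P)\simeq\Hom(c_!\Lambda,P^+)$, so $a$ determines a map $\tilde a:c_!\one\to M_P$. The same corollary with $Q=\E$ shows that $b$ factors uniquely through $b^+:P^+\to\delta_*\K_{X/k}$. By Corollary \ref{cor:orth}.(3), the restriction of $b^+$ to $\rho M_P$ lifts uniquely to $\tilde b:M_P\to\delta_*\omega_X$. We get a motivic triple $(M_P,\tilde a,\tilde b)$ and morphisms compatible with the maps $a$ and $b$:
\begin{equation}\label{eq:zigzag}
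\rho M_P\longrightarrow P^+\longleftarrow P.
\end{equation}

\begin{definition}\label{def:rt}
We put $[P,a,b]=\tilde b\,\tilde a\in\CH_0(\Fix(c))\otimes\Lambda$. Let $\F\in D_{\rm ctf}(X,\Lambda)$, and regard $u:c_2^*\F\to c_1^!\F$ as a map $c_!\Lambda\to\F\boxtimes D_{X/k}(\F)$. The \emph{refined trace} of $u$ is
\begin{equation}
\rTr(u)=[\F\boxtimes D_{X/k}(\F),u,{\rm ev}].
\end{equation}
For $c=\delta$ we put $rc_X(\F)=\rTr({\rm id}_\F)$.
\end{definition}

The class $[P,a,b]$ is linear in $a$ and in $b$, and is additive for direct sums. It is invariant under morphisms of triples by Proposition \ref{prop:model}. Its cycle class is $ba$ by \eqref{eq:zigzag}. Since $\Tr(u)={\rm ev}\circ u$ by definition (cf. \cite[\S3]{YZ}), \emph{this proves Theorem \ref{thm:main}.(1)}.

\begin{lemma}\label{lem:compute}
Let $(M,a,b)$ be a motivic triple with $M\in\sL$. If its realization admits a morphism to a triple $(P,a',b')$, then $[P,a',b']=ba$.
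\end{lemma}

\begin{proof}
By Corollary \ref{cor:orth}.(1), the map $M\to\rho_*P^+$ factors through a map $\varphi:M\to M_P$. We have $\varphi a=\tilde a$ by the uniqueness of $\tilde a$, and $\tilde b\varphi=b$ by Corollary \ref{cor:orth}.(3).
\end{proof}

For example, let $N=f_!\one$ with $f$ quasi-finite. Then $N\boxtimes DN$ is a finite iterated extension of objects $\Ex([S]^\T)$. Hence every cohomological correspondence on $f_!\Lambda$ supported on $c$ lifts uniquely to $N$, and its refined trace is the motivic trace of the lifting.

\begin{proposition}\label{prop:func}
\begin{itemize}
\item[(1)] The refined trace commutes with restriction to open subsets of $X$ and of $C$, with extensions of the perfect field $k$, and with finite \'etale extensions of $\Lambda$.
\item[(2)] Let $c':C'\to X'\times X'$ be a correspondence with $c'_1$ quasi-finite. Let $q:X\to X'$ be finite and $q_C:C\to C'$ proper, with $c'q_C=(q\times q)c$. Then $\rTr(q_*u)=q_{C*}\rTr(u)$.
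\item[(3)] Let $u$ be an endomorphism of a filtered complex with two graded pieces $\F',\F''\in D_{\rm ctf}(X,\Lambda)$, on which it induces $u',u''$. Then $\rTr(u)=\rTr(u')+\rTr(u'')$. In particular, $rc_X$ is additive in distinguished triangles.
\item[(4)] For $N\in D_{\rm ctf}(\Spec k,\Lambda)$, we have $rc_X(\F\otimes N)={\rm rank}N\cdot rc_X(\F)$.
\end{itemize}
\end{proposition}

\begin{proof}
The operations in (1) and (2) act on triples and on motivic triples. For (2), one uses the maps $c'_!\one\to(q\times q)_*c_!\one$ and $q_*\omega_X\to\omega_{X'}$, and the triple of $u$ goes to that of $q_*u$ \cite[Expos\'e III, 4.4]{SGA5}. By \eqref{eq:zigzag} and Lemma \ref{lem:compute}, it suffices to check that the image of $M_P$ lies in $\sL$. This is clear for (1). For (2), choose the stratification so that each stratum $U$ is finite \'etale over a smooth locally closed subscheme $q(U)$, up to a universal homeomorphism. A split cover of $U_1\times U_2$ is then a split cover of $q(U_1)\times q(U_2)$, as required.

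(3) Let $P_0$ be the fiber of $\F\boxtimes D_{X/k}(\F)\to\F''\boxtimes D_{X/k}(\F')$. The filtered endomorphism defines a map $\delta_*\Lambda\to P_0$. The restriction of ${\rm ev}$ to $P_0$ factors through
\[
\F'\boxtimes D_{X/k}(\F')\ \oplus\ \F''\boxtimes D_{X/k}(\F''),
\]
where it is the sum of the two evaluation maps (cf. \cite[Expos\'e III, 4.13]{SGA5}). So the triple on $P_0$ maps both to the triple of $u$ and to the direct sum of the triples of $u'$ and $u''$.

(4) The coevaluation of $N$ defines a morphism from $(\F\boxtimes D_{X/k}(\F),{\rm id},{\rm rank}N\cdot{\rm ev})$ to the triple of ${\rm id}_{\F\otimes N}$.
\end{proof}

\begin{remark}\label{rem:sharp}
Exchanging the two factors, we see that $\Tr(u)$ is also algebraic when $c_2$ is quasi-finite. Some such condition is needed. Take $k$ to be the perfection of $\mathbb F_p(t)$, $X=\mathbb A^1$, $C=X\times X$ and $\F=\Lambda=\mathbb F_\ell$. The trace map is then the restriction $H^2(X\times X,\Lambda(1))\to H^2(X,\Lambda(1))$ to the diagonal. Its image contains ${\rm Br}(k)[\ell]\neq0$, whereas $\CH_0(X)=0$.
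\end{remark}

\section{Localization on the diagonal}\label{sec:diag}

\subsection{}\label{sub:cut}
In this section $c=\delta$. Proper direct images and nearby cycles need not preserve $\sL$, so we have to remove the hypothesis $M\in\sL$ from Lemma \ref{lem:compute}. For this purpose we allow coefficients in an arbitrary $R\in\DM(k)$, and consider motivic triples
\begin{equation}\label{eq:Rtriple}
\delta_*\one\xrightarrow{\ a\ }M\xrightarrow{\ b\ }\delta_*\omega_X\otimes R,\qquad M\in\sP_c(X,X).
\end{equation}
We write $\langle M\rangle=ba\in H^0(X,\omega_X\otimes R)$.

Let $j:U\to X$ be an open immersion with complement $i:Z\to X$. Put $M_U=M|_{U\times U}$, and let $e(M_U)$ be either side of \eqref{eq:exchange} for $i_1=i_2=j$. The restriction of $a$ extends uniquely to $e(M_U)$, as we see from the right-hand side. The restriction of $b$ extends uniquely, as we see from the left-hand side. We denote the resulting composition by
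\[
\langle M\rangle_U\in H^0(X,\omega_X\otimes R).
\]
It depends only on the restricted triple on $U$, and is invariant under morphisms of such triples. The object $M_Z=(i\times1)^*(1\times i)^!M$ lies in $\sP_c(Z,Z)$ by Proposition \ref{prop:product}.(1).

\begin{lemma}\label{lem:cut}
There is a structure of motivic triple on $M_Z$ such that $\langle M\rangle=\langle M\rangle_U+i_*\langle M_Z\rangle$.
\end{lemma}

\begin{proof}
Localization in the second variable and then in the first gives an increasing filtration of $M$ with successive graded pieces
\[
M_1,\qquad(i\times i)_*M_Z,\qquad e(M_U),\qquad M_4.
\]
Here $M_1$ is extended by zero from $U\times Z$, so $\delta^*M_1=0$. By \eqref{eq:exchange}, $M_4$ is the image under $(1\times j)_*$ of a motive supported on $Z\times U$, so $\delta^!M_4=0$. Thus $a$ and $b$ pass to the middle subquotient, and their composition is unchanged. This subquotient is the direct sum of its two pieces, because one is extended by zero from $U\times X$ and the other is supported on $Z\times X$.
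\end{proof}

\subsection{}\label{sub:AS}
A uniformizer $\pi$ at $v\in\mathbb P^1$ has a symbol $\{\pi\}\in H^1(K,\one(1))$. By purity, $1$ and $\{\pi\}$ define a decomposition
\begin{equation}\label{eq:chi1}
\chi_v\one=\one\oplus\one(-1)[-1].
\end{equation}
The second projection is the residue $\partial_v$. For $N$ defined over $k$ we have $\chi_v(N_K)=N\otimes\chi_v\one$.

After a finite \'etale extension of $\Lambda$, there is a non-trivial character $\psi:\mathbb F_p\to\Lambda^\times$. For a function $g$, let $\mathcal L(g)$ be the $\psi$-part of the motive of the cover $y^p-y=g$. We use the same symbol for its realization.

\begin{lemma}\label{lem:AS}
If $g:Y\to\mathbb A^1$ is smooth and $N\in\DM(Y)$ is dualizable, then $\chi_\infty(N\otimes\mathcal L(tg))=0$.
\end{lemma}

\begin{proof}
This is the motivic form of a computation going back to \cite{KL85}. By the projection formula and smooth base change, we may assume $N=\one$, $Y=\mathbb A^1$ and $g=x$. We make the radicial base change $t=\sigma^{-p}$ and put $z=\sigma y$. The cover then extends to the finite morphism $\mathbb A^2_{z,\sigma}\to\mathbb A^2_{x,\sigma}$ given by $x=z^p-\sigma^{p-1}z$. An element $n\in\mathbb F_p$ acts by $z\mapsto z+n\sigma$. It acts trivially on the divisor $\sigma=0$, and fixes the classes $1$ and $\{\sigma\}$. So it acts trivially on \eqref{eq:chi1}, and the $\psi$-part vanishes.
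\end{proof}

\begin{theorem}\label{thm:local}
For every motivic triple \eqref{eq:Rtriple}, the class $\langle M\rangle$ lies in the image of
\begin{equation}\label{eq:points}
\bigoplus_{x\in|X|}H^0(k(x),R)\longrightarrow H^0(X,\omega_X\otimes R).
\end{equation}
\end{theorem}

\begin{proof}
The $\Lambda$-module $\Lambda$ is a direct summand of any finite \'etale extension, so we may assume that $\psi$ exists. We argue by induction on $\dim X$, for all base fields at once. The assertion is trivial for isolated points, so we assume that $X$ is reduced and has none.

By Proposition \ref{prop:product}.(3), there is a dense open subset $U$ such that $M_U$ is dualizable. Shrinking $U$, we also have a smooth function $h:U\to\mathbb A^1$. By Lemma \ref{lem:cut} and the induction hypothesis,
\begin{equation}\label{eq:congr}
\langle M'\rangle\equiv\langle M'\rangle_U
\end{equation}
modulo the image of \eqref{eq:points}. This holds for every motivic triple $M'$ on $X$, also after a finite extension of $k$.

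Put $g(x,y)=h(x)-h(y)$. The motive $\mathcal L(tg)=\mathcal L(th)\boxtimes\mathcal L(-th)$ is canonically trivial on the diagonal. Hence
\[
M_t=e(M_U\otimes\mathcal L(tg))
\]
is a motivic triple over $K$. Let $\alpha=\langle M_t\rangle\in H^0(X_K,\omega\otimes R)$.

For each $v$, the object $\chi_vM_t$ lies in $\sP_c$ by Proposition \ref{prop:product}.(4). We make it a motivic triple over $k(v)$. The first map is induced by $\one\to\chi_v\one$. The second is induced by $\partial_v\circ\{t\}:\chi_v\one\to\one$. Then $\langle\chi_vM_t\rangle=\partial_v(\{t\}\alpha)$. The reciprocity law on $\mathbb P^1$, which follows from the localization sequence, gives
\begin{equation}\label{eq:recip}
\sum_v\Tr_{k(v)/k}\langle\chi_vM_t\rangle=0.
\end{equation}
Only finitely many terms are non-zero.

We now compute the classes $\langle\chi_vM_t\rangle_U$. For $v=\infty$ the class vanishes by Lemma \ref{lem:AS}. Let $v\neq\infty$. Then $M_U\otimes\mathcal L(tg)$ extends over $\mathcal O_v$, and $\partial_v\{t\}={\rm ord}_v(t)$. So there is a morphism of motivic triples on $U_{k(v)}$
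\[
\big(M_U\otimes\mathcal L(t(v)g),\ a,\ {\rm ord}_v(t)\cdot b\big)\longrightarrow(\chi_vM_t)_U.
\]
Thus $\langle\chi_vM_t\rangle_U$ equals $\langle M\rangle_U$ for $v=0$, and vanishes for all other $v$. By \eqref{eq:congr} and \eqref{eq:recip}, we get $\langle M\rangle\equiv\langle M\rangle_U\equiv0$.
\end{proof}

\begin{theorem}\label{thm:indep}
Let $(M,a,b)$ be a motivic triple \eqref{eq:Rtriple} with $R=\one$. Then $ba=[\rho M,\rho a,\rho b]$ in $\CH_0(X)\otimes\Lambda$.
\end{theorem}

\begin{proof}
Put $P=\rho M$, and let $N$ be the homotopy fiber product of $M$ and $M_P$ over $\rho_*P^+$. It lies in $\sP(X,X)$ by Proposition \ref{prop:model}. The maps $a$ and $\tilde a$ have the same image in $\rho_*P^+$, so they lift to a map $a':\delta_*\one\to N$. The two maps $N\to\delta_*\omega_X$ induced by $b$ and $\tilde b$ become equal in $\delta_*\omega_X\otimes\E$, where both factor through $\rho_*b^+$. Hence their difference lifts to a map
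\[
b':N\to\delta_*\omega_X\otimes\E^\sharp[-1],
\]
and $ba-\tilde b\tilde a$ is the image of $b'a'$.

Since $\delta_*\one$ is compact, $a'$ factors through an object of $\sP_c(X,X)$. By Theorem \ref{thm:local}, the class $b'a'$ comes from $\bigoplus_xH^{-1}(k(x),\E^\sharp)$. This group is zero by Lemma \ref{lem:positive}.
\end{proof}

\begin{corollary}\label{cor:mot}
Let $w$ be an endomorphism of a constructible motive $M$ on $X$. Its motivic trace in $\CH_0(X)\otimes\Lambda$ equals $\rTr(\rho w)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:indep} to $(M\boxtimes DM,w,{\rm ev})$.
\end{proof}

\subsection{}\label{sub:compact}
Let $(P,a,b)$ be a triple. By compactness, $\tilde a$ factors through a map $M\to M_P$ with $M\in\sP_c(X,X)$. We obtain a motivic triple $M$ with $\langle M\rangle=[P,a,b]$, and morphisms of triples
\begin{equation}\label{eq:zigzag2}
\rho M\longrightarrow P^+\longleftarrow P.
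\end{equation}

\begin{corollary}\label{cor:push}
Let $f:X\to X'$ be proper and $u$ an endomorphism of $\F\in D_{\rm ctf}(X,\Lambda)$. Then $f_*\rTr(u)=\rTr(f_*u)$.
\end{corollary}

\begin{proof}
Take for $P$ the triple of $u$. The functor $(f\times f)_*$ preserves $\sP_c$ and $\sD$, and sends $P$ to the triple of $f_*u$. We have $\langle(f\times f)_*M\rangle=f_*\langle M\rangle$. Now apply $(f\times f)_*$ to \eqref{eq:zigzag2} and use Theorem \ref{thm:indep}.
\end{proof}

\subsection{}
Let $v\in\{0,\infty\}$, with uniformizer $\pi=t^{\pm1}$. Let $K_v$ be the algebraic closure of $K$ in the field of Hahn series $k((\pi^{\mathbb Q}))$. It is a henselian valued field with residue field $k$. Since $k$ is perfect, $K_v\otimes_k\bar k$ is algebraically closed. Forming $i^*j_*$ over the valuation ring of $K_v$, we get a functor
\[
\Psi_v:D^b_c(Y_K,\Lambda)\to D^b_c(Y,\Lambda),
\]
which becomes the usual nearby cycles functor over $\bar k$. By Gabber's theorems \cite[\S4]{Ill94}, it commutes with external products and with duality. Hence it preserves $\sD$, and it sends the triple of ${\rm id}_\F$ to that of ${\rm id}_{\Psi_v\F}$ (cf. \cite[Proposition 1.3.5]{Var07}).

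\begin{corollary}\label{cor:sp}
For every $\F\in D_{\rm ctf}(X_K,\Lambda)$, we have $rc_X(\Psi_0\F)=rc_X(\Psi_\infty\F)$.
\end{corollary}

\begin{proof}
Apply \ref{sub:compact} over the perfection of $K$ to the triple $P$ of ${\rm id}_\F$, and descend to $K$ by (M1). We make $\chi_vM$ a motivic triple by means of the \emph{first} projection in \eqref{eq:chi1}. The realization of this projection is the canonical map $\chi_v\Lambda\to\Psi_v\Lambda=\Lambda$, because $\pi$ has roots of all orders in $K_v$. Thus we have morphisms of triples
\[
\rho\chi_vM\longrightarrow\Psi_v\rho M\longrightarrow\Psi_vP^+\longleftarrow\Psi_vP.
\]
By Proposition \ref{prop:product}.(4) and Theorem \ref{thm:indep}, we get $rc_X(\Psi_v\F)=\langle\chi_vM\rangle$.

Taking closures of cycles, we extend $\langle M\rangle\in\CH_0(X_K)\otimes\Lambda$ to a class in $\CH_1(X\times\mathbb P^1)\otimes\Lambda$. Then $\langle\chi_vM\rangle$ is its restriction to $X\times\{v\}$, which is the same for $v=0$ and $v=\infty$.
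\end{proof}

\section{Applications: pencil formula and Saito's conjecture}\label{sec:appl}

\subsection{}\label{sub:pencil}
Let $X$ be a non-empty closed subscheme of $\mathbb P=\mathbb P^n$, with $n\geq\dim X+3$. We regard $\F\in D_{\rm ctf}(X,\Lambda)$ as a complex on $\mathbb P$. Identify $\mathbb P(T^*\mathbb P)$ with the universal hyperplane $\mathbb H\subseteq\mathbb P\times\mathbb P^\vee$. Let $\Sigma\subseteq\mathbb H$ be the projectivization of $SS(\F)$, and $\Gamma$ the projectivization of the cycle $CC(\F)$. By Beilinson \cite[Theorems 1.3 and 3.2]{Bei16}, $\Sigma$ is of pure dimension $n-1$. Moreover $\mathbb H\to\mathbb P^\vee$ is universally locally acyclic outside $\Sigma$ relatively to the pull-back of $\F$.

Choose a line $L\subseteq\mathbb P^\vee$ with axis $B\subseteq\mathbb P$, and a hyperplane $H\in L$. Put $\widetilde{\mathbb P}=\mathbb H\times_{\mathbb P^\vee}L$; it is the blow-up of $\mathbb P$ along $B$. By a dimension count, a general choice satisfies the following conditions.
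\begin{enumerate}
\item The set $\Sigma_L=\Sigma\cap\widetilde{\mathbb P}$ is finite. It meets neither $B\times L$ nor the fiber over $H$.
\item The immersions of $H$ and of $B$ in $\mathbb P$ are properly $SS(\F)$-transversal, and $\dim(X\cap H)<\dim X$.
\end{enumerate}
Such a choice exists over $k$ if $k$ is infinite, and over an extension of degree prime to $\ell$ otherwise. Identify $L$ with $\mathbb P^1$ so that $H=\infty$. Put $\widetilde X=X\times_{\mathbb P}\widetilde{\mathbb P}$, with projections $\pi:\widetilde X\to X$ and $f:\widetilde X\to\mathbb P^1$. We view $\Sigma_L$ as a subset of $X$, and define the zero-cycle
\begin{equation}
\mu=-\sum_{x\in\Sigma_L}{\rm dimtot}\,R\Phi_{\bar x}(\pi^*\F,f)\cdot[x].
\end{equation}

For smooth $X$, the first formula below is a form of \cite[Proposition 5.3.7]{UYZ}, and the cycle class of the second is computed in \cite[\S6]{YZ}.

\begin{proposition}[Pencil formula]\label{prop:pencil}
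In $\CH_0(X)\otimes\Lambda$, we have
\begin{align}
cc_X(\F)-2\,cc_{X\cap H}(\F|_H)+cc_{X\cap B}(\F|_B)&=\mu,\label{eq:pencilcc}\\
rc_X(\F)-2\,rc_{X\cap H}(\F|_H)+rc_{X\cap B}(\F|_B)&=\mu.\label{eq:pencilrc}
\end{align}
\end{proposition}

\begin{proof}
Let $h$ and $h'$ be the hyperplane classes of $\mathbb P$ and $\mathbb P^\vee$. The tautological line subbundle of $T^*\mathbb P$ on $\mathbb H$ has first Chern class $-h-h'$. Let $\mathbb P_m$ denote $\mathbb P$, $H$, $B$ for $m=0,1,2$, so that $c(T^*\mathbb P_m)=(1-h)^{n+1-m}$.

By \cite[Theorem 7.6]{Sai17}, the cycle $CC(\F|_{\mathbb P_m})$ is $(-1)^m$ times the direct image in $T^*\mathbb P_m$ of the intersection of $CC(\F)$ with $T^*\mathbb P|_{\mathbb P_m}$. By transversality, the linear projection is defined on the projectivization of this intersection, and it preserves the tautological bundle. We express the intersection of a cone with the zero section by its Segre class \cite[Example 4.1.8]{Ful98}, and find
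\[
cc_{X\cap\mathbb P_m}(\F|_{\mathbb P_m})={\rm pr}_{1*}\left(\left\{\frac{(-h)^m(1-h)^{n+1-m}}{1-h-h'}\right\}_{n-1}\cap\Gamma\right)\quad{\rm in}\quad\CH_0(X).
\]
Here $\{-\}_{n-1}$ is the part of degree $n-1$. Since $(1-h)^2+2h(1-h)+h^2=1$, the left-hand side of \eqref{eq:pencilcc} is obtained from
\[
\left\{\frac{(1-h)^{n-1}}{1-h-h'}\right\}_{n-1}=\Big\{\sum_{j\geq0}h'^{\,j}(1-h)^{n-2-j}\Big\}_{n-1}=h'^{\,n-1}.
\]
So it is the image of the intersection of $\Gamma$ with $\widetilde{\mathbb P}$ in $\mathbb H$. Over $\mathbb P\setminus H$, the subscheme $\widetilde{\mathbb P}$ is the projectivization of the nowhere vanishing section $df$. Hence the multiplicity at $x$ is $(CC(\F),df)_x$. The Milnor formula \cite[Theorem 5.9]{Sai17} now gives \eqref{eq:pencilcc}.

For \eqref{eq:pencilrc}, we may assume by Proposition \ref{prop:func}.(1) that $\psi$ exists. Let $\mathcal G$ be the extension by zero of $\mathcal L(tx)$ from $\mathbb A^1_K$ to $\mathbb P^1_K$, and put
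\[
\F_t=\pi^*\F\otimes f^*\mathcal G.
\]
The cohomology of $\mathcal G$ on $\mathbb P^1_{\bar K}$ vanishes, and so does that of $\Psi_v\mathcal G$ on $\mathbb P^1_{\bar k}$. On $\mathbb A^1$ we have $\Psi_0\mathcal G=\Lambda$, and $\Psi_\infty\mathcal G=0$ by \cite[Th\'eor\`eme 1.3.1.2]{Lau87}. It follows that the stalk $N$ of $\Psi_0\mathcal G$ at $\infty$ has rank $-1$, and that $\Psi_\infty\mathcal G=0$ everywhere. Outside $\Sigma_L$, local acyclicity gives
\[
\Psi_v\F_t\simeq\pi^*\F\otimes f^*\Psi_v\mathcal G
\]
(cf. \cite[Appendice \`a Th. finitude, 2.10]{SGA4h}).

The complex $\Psi_0\F_t$ equals $\pi^*\F$ on $f^{-1}(\mathbb A^1)$, because $\mathcal L(tx)$ extends to a local system across $t=0$. It equals $\F|_H\otimes N$ on $f^{-1}(\infty)$. There is also a distinguished triangle $\F\to\pi_*\pi^*\F\to\F|_B\langle-1\rangle\xrightarrow{+1}$. By Proposition \ref{prop:func} and Corollary \ref{cor:push}, the class $\pi_*rc_{\widetilde X}(\Psi_0\F_t)$ is the left-hand side of \eqref{eq:pencilrc}.

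The complex $\Psi_\infty\F_t$ is supported on $\Sigma_L$. Its rank at $x$ is $-{\rm dimtot}\,R\Phi_{\bar x}(\pi^*\F,f)$. This consequence of Laumon's formula for the rank of the local Fourier transform is due to Abe \cite[\S6]{Abe}; a proof is also given in \cite[\S6]{YZ}, within the proof of the cohomological Milnor formula. On a point, $rc$ is the rank, since the cycle class map is injective there. Thus $\pi_*rc_{\widetilde X}(\Psi_\infty\F_t)=\mu$, and we conclude by Corollary \ref{cor:sp}.
\end{proof}

\begin{theorem}\label{thm:saito}
Let $X$ be a closed subscheme of a smooth scheme and $\F\in D_{\rm ctf}(X,\Lambda)$. Then
\[
rc_X(\F)=cc_X(\F)\otimes1\quad{\rm in}\quad\CH_0(X)\otimes\Lambda.
\]
\end{theorem}

\begin{proof}
Both classes commute with finite extensions of $k$. An extension of degree prime to $\ell$ induces an injection on $\CH_0(X)\otimes\Lambda$. For projective $X$, the theorem therefore follows from Proposition \ref{prop:pencil} by induction on $\dim X$, starting from the empty scheme. Both classes commute with open restriction, so the quasi-projective case follows by extending $\F$ by zero to a projective closure.

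In general, Chow's lemma and noetherian induction show that $K_0(X,\Lambda)$ is generated by complexes $g_*\F'$, where $g:X'\to X$ is proper and $X'$ is quasi-projective. If $X$ is closed in a smooth scheme $Y$, then $X'$ is closed in some $\mathbb P^m\times Y$. The main theorem of \cite{Abe}, applied to the projection ${\rm pr}:\mathbb P^m\times Y\to Y$, says that $CC({\rm pr}_*\F')$ equals the direct image of $CC(\F')$ in $\CH_{\dim Y}({\rm pr}_\circ SS(\F'))[1/p]$. The set ${\rm pr}_\circ SS(\F')$ lies above $X$. Intersecting with the zero section gives $cc_X(g_*\F')=g_*cc_{X'}(\F')$ in $\CH_0(X)[1/p]$. By Corollary \ref{cor:push}, we are reduced to the quasi-projective case.
\end{proof}

\begin{corollary}\label{cor:eigen}
Assume that $\Lambda$ is a field and that $c_1$ is finite. Let $q:X\to Y$ be a finite morphism to a closed subscheme of a smooth scheme, with $qc_1=qc_2$. Let $w$ be the endomorphism of $q_*\F$ induced by $u:c_2^*\F\to c_1^!\F$. Assume that its eigenvalues on the stalks lie in $\Lambda$. Then
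\begin{equation}
(qc_1)_*\rTr(u)=\sum_{\lambda\in\Lambda}cc_Y((q_*\F)_\lambda)\otimes\lambda\quad{\rm in}\quad\CH_0(Y)\otimes\Lambda.
\end{equation}
\end{corollary}

\begin{proof}
The left-hand side is $\rTr(w)$ by Proposition \ref{prop:func}.(2). The endomorphism $w$ is killed by a polynomial that splits over $\Lambda$. So $q_*\F=\bigoplus_\lambda(q_*\F)_\lambda$, with $w-\lambda$ nilpotent on $(q_*\F)_\lambda$. A nilpotent endomorphism has refined trace zero: apply Proposition \ref{prop:func}.(3) to the canonical filtration, and then to the filtration of each cohomology sheaf by the kernels of its powers. It remains to use linearity and Theorem \ref{thm:saito}.
\end{proof}

The algebraicity of the trace also has a numerical consequence.

\begin{corollary}
Assume that $X$ is proper and $c_1$ is finite. Let $m$ be the greatest common divisor of the degrees of the closed points of $\Fix(c)$. Then the trace of $u$ on $R\Gamma(X_{\bar k},\F)$ lies in $m\Lambda$.
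\end{corollary}

\begin{proof}
By the Lefschetz--Verdier formula and Theorem \ref{thm:main}.(1), this trace is the degree of $\rTr(u)$.
\end{proof}

\subsection{}\label{sub:limit}
Finally, we remove the assumption on the cohomological dimension of $k$. Any perfect field $k$ of characteristic $p$ is the filtered union of the perfections $k_0$ of its finitely generated subfields, and each $k_0$ has finite $\ell$-cohomological dimension. The data $(X,c,\F,u)$ descend to some $k_0$. We define $\rTr(u)$ by base change from $k_0$. Two descents become isomorphic over a larger $k_0$, so the result is well-defined by Proposition \ref{prop:func}.(1).

Each statement in the introduction involves finitely many schemes, constructible objects and morphisms, which descend in the same way. Traces and characteristic cycles commute with extensions of perfect fields. Hence these statements, and the corollaries above, hold over $k$.

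\end{document}
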